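\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TW}{\mathrm{TW}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\fF}{\mathfrak F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\par\smallskip}

\title{Quantization and existence of travelling waves with vortices of arbitrary degree in the Gross--Pitaevskii equation in $\R^2$ for small speed}
\author{Claude}
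\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the energy levels of the slow travelling waves of the planar Gross--Pitaevskii equation. If $P$ is the momentum and $c$ the speed, the finite limits of $cP/2\pi$ as $c\to0$ are exactly the positive integers other than $2$. Such waves concentrate on translating configurations of point vortices with integer circulations. Conversely, every isolated configuration is realized at every small speed, whatever its circulations. In particular, there are travelling pairs of vortices of degrees $\pm n$ for all $n$. The construction does not require the vortices to be nondegenerate.
\end{abstract}

\section{Introduction and statement of the results}

The Gross--Pitaevskii equation
\[ i\partial_t\mathfrak u+\Delta\mathfrak u-(|\mathfrak u|^2-1)\mathfrak u=0,\qquad |\mathfrak u|\to1\ \text{ as }|x|\to\infty, \]
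describes a condensate filling the plane. A function $\mathfrak u=v(x_1,x_2+ct)$ solves it when
\[ 0=(\TW_c)(v):=-ic\partial_{2}v-\Delta v-(1-|v|^2)v. \]
We identify $\R^2$ with $\C$, and write $x^\perp=(-x_2,x_1)$ and $\langle f,g\rangle=\int\Re(f\bar g)$. We also set
\[ \eta=1-|v|^2,\qquad e(v)=\tfrac12|\nabla v|^2+\tfrac14\eta^2,\qquad E(v)=\int_{\R^2}e(v). \]
A \emph{travelling wave} is a nonconstant solution of $(\TW_c)$ with $c>0$ and finite energy. For $c\le1$ it is bounded by a universal constant \cite{Fa}, and so are its derivatives of any given order. After a change of phase it tends to $1$ at infinity, and $|\nabla v|+|\eta|=O(|x|^{-2})$ \cite{Gr}. Its momentum $P(v)=\frac12\langle i\partial_2v,v-1\rangle$ satisfies the Pohozaev identity (see \cite{BGS})
\begin{equation}\label{poho}
cP(v)=\frac12\int_{\R^2}\eta^2 .
\end{equation}

\subsection{Travelling waves at small speed}

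Travelling waves exist for small speed \cite{BS}, for every momentum \cite{BGS}, and for every $c\in(0,\sqrt2)$ \cite{GLQW}. The lowest one is well understood when $c$ is small. Chiron and Pacherie constructed a smooth branch made of two vortices of degrees $\pm1$ \cite{CP1}. They proved in \cite{CP2} that it is nondegenerate, with $cP\to2\pi$ and $E\sim2\pi\ln(1/c)$, and presented this as a step towards a classification. They then identified the branch with the minimizers of the energy at large momentum \cite{CP3}.

Less is known above this level. Excited branches were computed by Chiron and Scheid \cite{CS}. Liu and Wei \cite{LW} constructed waves with $n(n+1)/2$ pairs of vortices of degrees $\pm1$, for $n\le34$, and for larger $n$ under an assumption on the Adler--Moser polynomials. Our first result gives the complete list of levels.

\begin{theorem}\label{levels}
Let $\mathcal N=\{1,3,4,5,\dots\}$ be the set of positive integers other than $2$.
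\begin{enumerate}
\item[i.] Let $v_k$ be travelling waves of speeds $c_k\to0$, with $c_kP(v_k)\to2\pi N$ for some real number $N$. Then $N\in\mathcal N$ and $E(v_k)=(2\pi N+o(1))\ln(1/c_k)$.
\item[ii.] For every $N\in\mathcal N$ there exist $c_0>0$ and, for each $0<c<c_0$, a travelling wave $v_c$ of speed $c$, such that $cP(v_c)\to2\pi N$ as $c\to0$.
\end{enumerate}
\end{theorem}

\subsection{Translating configurations of vortices}

We call \emph{profile} a nonconstant solution $u$ of the Ginzburg--Landau equation $(\TW_0)$ in $\R^2$ with $1-|u|^2\in L^2$. By \cite{BMR}, a profile satisfies $|u|\le1$ and $|u|\to1$ at infinity, its degree $d$ at infinity is not zero, and
\begin{equation}\label{bmr}
\int_{\R^2}(1-|u|^2)^2=2\pi d^2 .
\end{equation}
In polar coordinates $(r,\omega)$, the only profile of the form $f(r)e^{id\omega}$ is, up to a phase, the radial vortex $V_d$ \cite{HH}. Nonradial profiles exist \cite{CLWY}.

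A \emph{translating configuration} consists of nonzero integers $d_1,\dots,d_q$ with sum zero and of distinct points $z_1,\dots,z_q\in\C$ such that
\begin{equation}\label{conf}
f_j(z):=\frac12+\sum_{l\ne j}\frac{d_l}{z_j-z_l}=0,\qquad 1\le j\le q .
\end{equation}
Its \emph{level} is the integer $\frac12\sum d_j^2$. It is \emph{isolated} if the only nearby solutions of \eqref{conf} are its translates.

\begin{theorem}\label{limit}
Let $v_k$ be travelling waves of speeds $c_k\to0$, with $c_kP(v_k)\to2\pi N$. Along a subsequence, there are finitely many points $x_j=x_j^k$, with mutual distances going to infinity, such that each $v_k(x_j+\cdot)$ converges locally to a profile, and $|v_k|\to1$ far from these points. The points split into groups of diameter $O(1/c_k)$, at distances much larger than $1/c_k$ from each other. After a translation and multiplication by $c_k$, each group converges to a translating configuration, the degrees of points with the same limit being added. The levels of these configurations add up to $N\ge1$, and $E(v_k)=(2\pi N+o(1))\ln(1/c_k)$.
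\end{theorem}

The main part of the paper is the converse.

\begin{theorem}\label{exist}
Let $(d_j,z_j)_{1\le j\le q}$ be an isolated translating configuration. There exist $c_0>0$ and, for each $0<c<c_0$, a travelling wave $v_c$ of speed $c$ and points $x_j(c)$, such that, as $c\to0$,
\[ cx_j(c)\to z_j,\qquad cP(v_c)\to\pi\sum d_j^2,\qquad E(v_c)\sim\pi\sum d_j^2\,\ln(1/c). \]
The family $v_c(x_j(c)+\cdot)$ is relatively compact in $C^\infty_{\rm loc}$, and its limits as $c\to0$ are profiles of degree $d_j$. If $|d_j|\le3$, they equal $V_{d_j}$ up to a phase. Finally, $|v_c(x)|\to1$ when $c\to0$ and $\min_j|x-x_j(c)|\to\infty$.
\end{theorem}

For $d=(n,-n)$, system \eqref{conf} reads $z_1-z_2=2n$. This gives the following consequence.

\begin{corollary}
For every $n\ge1$ and every sufficiently small $c>0$, there is a travelling wave of speed $c$ made of two profiles of degrees $\pm n$, located at $(\pm n\vec e_1+o(1))/c$.
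\end{corollary}

For $|d_j|\ge4$ we do not prove that the limiting profile is radial. We also make no claim on uniqueness, or on continuity with respect to $c$.

\subsection{Vortices without nondegeneracy}

The constructions of \cite{CP1,LW} rest on the nondegeneracy of $V_{\pm1}$: the bounded solutions of the linearized equation come from translations and phase \cite{PR}. This property was recently proved for $V_{\pm2}$ and $V_{\pm3}$ \cite{DLMWY}, and we use it only for the radiality statement in Theorem \ref{exist}. In general, we glue the whole set of profiles of degree $d$, to which the rotations give topological degree one. This requires the following compactness property.

\begin{proposition}\label{compact}
Every sequence of profiles of degree $d$ has a subsequence which, after translations, converges uniformly on $\R^2$ to a profile of degree $d$.
\end{proposition}

Ovchinnikov and Sigal \cite{OS} proposed to build profiles from vortices at a large distance $\Lambda$, using the term of order $\Lambda^{-2}$ in their interaction. Esposito \cite{Es} and Kurzke \cite{Ku} showed that this term vanishes at equilibria. Chen, Liu, Wei and Yang \cite{CLWY} excluded the splitting into simple vortices, in a symmetric class of solutions on cones, through a sign in an expansion of the potential energy. The obstruction used here is a term of order $\Lambda^{-4}\ln\Lambda$. Nonradial profiles produce larger terms, but those depend analytically on the parameters, and so cannot cancel a logarithm.

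\subsection{Plan of the proofs}

Theorem \ref{limit} is proved in section \ref{s2}, with the stress tensor, in the spirit of \cite{BBH,BMR}. In section \ref{s3} we count translating configurations, and we deduce Theorem \ref{levels} from Theorems \ref{limit} and \ref{exist}. Section \ref{s4} writes the equation in a fixed Hilbert space. This setting is used in section \ref{s5} for Proposition \ref{compact}, and in section \ref{s6} for Theorem \ref{exist}.

Constants $K$ never depend on the index of the sequence under study. We omit this index and extract subsequences freely.

\section{Limits of slow travelling waves}\label{s2}

\subsection{Local identities and estimates}

Define the current $J=\Im(\bar v\nabla v)$ and the stress tensor $T=(\Re(\partial_lv\,\partial_{l'}\bar v))_{l,l'}-e(v)\,\mathrm{Id}$. For smooth $v$ and real $\chi\in C_c^\infty$, an integration by parts gives
\begin{equation}\label{force}
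\langle(\TW_c)(v),\chi\nabla v\rangle=\fF(v,\chi):=\int T\nabla\chi-\frac c2\,\vec e_1\int J\cdot\nabla^\perp\chi .
\end{equation}
Consider the field of point vortices
\[ b(x)=\sum_jd_j\frac{(x-x_j)^\perp}{|x-x_j|^2}. \]
Let $x_j=z_j/c$, and let $\chi$ equal $1$ near $x_j$ and $0$ near the other points. Replacing $J$ by $b$ and $T$ by $b\otimes b-\frac12|b|^2\mathrm{Id}$ in $\fF$, we get by a residue computation
\begin{equation}\label{pvforce}
\int\big(b\otimes b-\tfrac12|b|^2\mathrm{Id}\big)\nabla\chi-\frac c2\,\vec e_1\int b\cdot\nabla^\perp\chi=2\pi c\,d_j\overline{f_j(z)} .
\end{equation}
A solution satisfies $\dv J=\frac c2\partial_2\eta$. Where $v=\rho e^{i\theta}$, the equation becomes
\begin{equation}\label{hydro}
\dv(\rho^2\nabla\theta)=\frac c2\partial_2\eta,\qquad \eta=1-\rho^2=\nabla\theta\cdot\nabla\theta+c\partial_2\theta-\frac{\Delta\rho}{\rho}.
\end{equation}
We write $\Xi=(\nabla\theta,1-\rho)$. In the next lemma $\rho$ and $\theta$ may be complex valued, and $p$ ranges over a fixed finite set of integers.

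\begin{lemma}\label{reg}
There is $\delta_0>0$ such that, if \eqref{hydro} holds in $B(x,R)$ with $R\ge1$ and $c+\|\Xi\|_\infty\le\delta_0$, then
\begin{equation}\label{Hp}
R^p\|\nabla^p\Xi\|_{L^2(B(x,R/2))}\le K\|\Xi\|_{L^2(B(x,R))}.
\end{equation}
If moreover $c=0$ and $\|\Xi\|_{L^2}\le M$, then at the point $x$,
\begin{equation}\label{symbol}
R^{p+1}|\nabla^p\nabla\theta|+R^{p+2}|\nabla^p(1-\rho)|\le K(M).
\end{equation}
The difference $(\sigma,\varphi)$ of two such solutions $(\rho,\theta)$, or a solution of the linearized system, satisfies
\begin{equation}\label{diff}
R^{p+1}|\nabla^p\nabla\varphi|+R^{p+2}|\nabla^p\sigma|\le K(M)\sup_{B(x,R)}(|\varphi|+|\sigma|).
\end{equation}
\end{lemma}

\begin{proof}
In the variable $(\cdot-x)/R$, the system is
\[ \curl\Xi_1=0,\qquad\dv\Xi_1=\dv G_1(\Xi),\qquad(2-R^{-2}\Delta)\Xi_2=G_2(\Xi), \]
where $G$ is a polynomial with $G(0)=0$ and $G'(0)=O(c)$. For $\frac12\le s<s'\le1$, interior estimates give, uniformly in $R$,
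\[ \|\Xi\|_{H^p(B_s)}\le K\|G(\Xi)\|_{H^p(B_{s'})}+K(s'-s)^{-K}\|\Xi\|_{L^2(B_1)}. \]
By Moser's inequality, $\|G(\Xi)\|_{H^p}\le K\delta_0\|\Xi\|_{H^p}$. The usual iteration on $s$ gives \eqref{Hp}. Thus $\Xi$ and its rescaled derivatives are $O(M/R)$. When $c=0$, $G_2$ vanishes to second order, so the last equation improves this to $O(R^{-2})$ for $\Xi_2$.

For a difference, multiply the two equations by $\chi^2\bar\varphi$ and $\chi^2\bar\sigma$, where $\chi$ is a cutoff at scale $R$. This yields
\[ \int\chi^2(|\nabla\varphi|^2+|\sigma|^2)\le K\int|\nabla\chi|^2(|\varphi|^2+|\sigma|^2). \]
We then repeat the previous argument for a linear system whose coefficients are controlled by \eqref{symbol}.
\end{proof}

\subsection{Proof of Theorem \ref{limit}}\label{s22}

By \eqref{poho}, $\eta$ is bounded in $L^2$. Steps 1 and 2 also apply, with $c=0$, to a sequence of profiles of fixed degree.

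\step1{Extraction of the profiles.}
If $|\eta|$ stays away from zero at a sequence of points, then $v$ converges around them to a profile, which carries at least $2\pi$ of $\int\eta^2$. After finitely many extractions, we obtain points $x_1,\dots,x_q$ moving apart and profiles of degrees $d_j$ such that, with $r=\min_j|x-x_j|$,
\[ \sup_{r\ge R}(|\eta|+|\nabla v|)=o_R(1). \]
Here $o_R(1)$ tends to zero when $k\to\infty$ and then $R\to\infty$. The bound on $\nabla v$ holds because a solution of $(\TW_0)$ of modulus one is constant. Fix $R_0$ such that $c+|\Xi|\le\delta_0$ for $r\ge R_0$.

\step2{We have $\|\nabla\theta-b\|_{L^2(r\ge R)}=o_R(1)$.}
Let $a=\chi\nabla\theta$, with $\chi=0$ for $r\le R_0$ and $\chi=1$ for $r\ge2R_0$. Then $\curl a$ is bounded, is supported in $\{r\le2R_0\}$, and has mass $2\pi d_j$ near $x_j$. Moreover $\dv a=\dv G$, where $G=a-J+\frac c2\eta\vec e_2$ is bounded, and
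\[ G=\eta(\nabla\theta+\tfrac c2\vec e_2)\quad\text{for }r\ge2R_0. \]
Since $a\to0$ at infinity, $a=\nabla^\perp\Delta^{-1}\curl a+\Pi G$, where $\Pi$ is the $L^2$ projection on gradients. The first term is $b+O(r^{-2})$. Next, $\|G\|_{L^2(r\ge R')}=o_{R'}(1)$, while $|\Pi(G1_{r\le R'})|\le K(R')r^{-2}$ for $r\ge2R'$. This proves the claim.

It follows that $n(R):=\|\Xi\|_{L^2(R\le r\le2R)}$ is bounded, and that $\|\nabla\theta\|_{L^4(r\ge R)}=o_R(1)$. Using \eqref{Hp} on dyadic shells and \eqref{hydro}, we get
\begin{equation}\label{neck}
\|\nabla\rho\|_{L^2(r\ge R)}+\|\eta-c\partial_2\theta\|_{L^2(r\ge R)}=o_R(1).
\end{equation}
Also $q\ge1$. Otherwise $\nabla\theta=\Pi G$ gives $\|\nabla\theta\|_2\le o(1)\|\eta\|_2$, the second equation of \eqref{hydro} multiplied by $\rho(1-\rho)$ gives $\|\eta\|_2\le o(1)\|\nabla\theta\|_2$, and $v$ is constant.

\step3{The groups.}
Let $\ell\to\infty$. On a region where $r$ is comparable to $\ell$, Step 2 and \eqref{neck} show that $J-b\to0$ in $L^2$ and $T-(b\otimes b-\frac12|b|^2\mathrm{Id})\to0$ in $L^1$. Let $\chi$ be a radial cutoff at scale $\ell$ around a point $x_i$. Suppose that each $|x_j-x_i|$ is either $o(\ell)$ or much larger than $\ell$. Let $I$ be the set of indices of the first kind, and $D=\sum_Id_j$.

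Define the groups by the relation $|x_j-x_l|=O(1/c)$. If $I$ is a group we can take $\ell\gg1/c$. Then $0=\fF(v,\chi)=O(1/\ell)+c(\pi D+o(1))\vec e_1$, so $D=0$. Hence $|b|\le K\min(r^{-1},c^{-1}r^{-2})$ and $\|\nabla\theta\|^2_{L^2(r\ge R_0)}\le K\ln(1/c)$. Now \eqref{neck} and \eqref{bmr} give $\int\eta^2\to2\pi\sum d_j^2$, that is, $N=\frac12\sum d_j^2$.

If instead $\ell\ll1/c$, set $y=x-x_i$ and test the equation with $\chi\,y\cdot\nabla v$. Since $\operatorname{tr}T=-\eta^2/2$,
\[ \frac12\int\chi\eta^2=\int y\cdot T\nabla\chi-\frac c2\int J\cdot\nabla^\perp(\chi y_1)=\pi D^2+o(1)+O(c\ell). \]
Therefore
\begin{equation}\label{cluster}
D^2=\sum_{j\in I}d_j^2 .
\end{equation}
In particular, points of a group with the same rescaled limit have a nonzero total degree, and merging them preserves the sum of the squares. Finally, \eqref{force} and \eqref{pvforce} at the scale $1/c$ give \eqref{conf} in the limit.

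\step4{The energy.}
By the above, $E(v)=\frac12\int_{1\le r\le1/c}|b|^2+O(\sqrt{\ln(1/c)})$. For all but finitely many $s\in(0,1)$, \eqref{cluster} applies with $\ell=c^{-s}$, and so $\ell\int_{\{r=\ell\}}|b|^2\to2\pi\sum d_j^2$. This quantity is uniformly bounded. The coarea formula and dominated convergence give $E(v)\sim2\pi N\ln(1/c)$. \qed

\subsection{Two distant pairs}

\begin{lemma}\label{twopairs}
In Theorem \ref{limit}, the points cannot form exactly two groups, each made of two points of degrees $1$ and $-1$.
\end{lemma}

\begin{proof}
Suppose they do, and let $Z\gg1/c$ be the distance between the groups. With the notation of Step 2,
\[ \partial_1a_1+(1-\tfrac{c^2}2)\partial_2a_2=\dv\tilde G,\qquad \tilde G=\eta\nabla\theta+\frac c2\Big(|\nabla\theta|^2-\frac{\Delta\rho}\rho\Big)\vec e_2\quad\text{for }r\ge2R_0 , \]
and $\tilde G$ is bounded. Hence $a=b_c+\Pi_c\tilde G$. Here $b_c$ is the convolution of $\curl a$ with a homogeneous kernel that tends to the Biot--Savart kernel, so that $|b_c|\le K/(cr^2)$. The operator $\Pi_c$ is bounded on $L^2$, with kernel $O(|x|^{-2})$, uniformly in $c$.

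Put $\tilde n(R)=n(R/2)+n(R)+n(2R)$. By \eqref{Hp} and \eqref{hydro}, $\|\tilde G\|_{L^1}\le K\sqrt{\ln(1/c)}$, and the $L^2$ norms of $\tilde G$, $\eta$ and $\nabla\rho$ on $\{R\le r\le2R\}$ are $o_R(1)\tilde n(R)$. The number $M=\sup_{R\ge R_0}Rn(R)$ is finite by the decay of $v$. Separating the part of $\tilde G$ in $\{R/2\le r\le4R\}$ from the rest, we obtain
\[ R\big(\|\nabla\theta-b_c\|+\|\eta\|+\|\nabla\rho\|\big)_{L^2(R\le r\le2R)}\le K\sqrt{\ln(1/c)}+o_R(1)M . \]
This gives first $M\le K/c$. It then shows that, at the scale $Z$, $\eta$ and $\nabla\rho$ are negligible, and that after a translation
\[ cZ^2\nabla\theta(Z\,\cdot)\to\nabla\Im H,\qquad H=-\frac2{z-z_1}-\frac2{z-z_2},\qquad|z_1-z_2|=1, \]
in $L^2_{\rm loc}(\C\setminus\{z_1,z_2\})$. Take a cutoff $\chi$ at the scale $Z$ around the first group. Since this group has degree zero, $\int J\cdot\nabla^\perp\chi=-\int\eta\nabla\theta\cdot\nabla^\perp\chi$. Passing to the limit in $c^2Z^3\fF(v,\chi)=0$, we find that $(H')^2$ has no residue at $z_1$. But this residue is $-16(z_1-z_2)^{-3}$.
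\end{proof}

\section{Translating configurations and proof of Theorem \ref{levels}}\label{s3}

A nonempty set of indices is \emph{neutral} if its degrees add up to zero. The term $(q-1)!$ below is the classical count of O'Neil \cite{ON}.

\begin{lemma}\label{count}
Let $d_1,\dots,d_q$ be nonzero integers with sum zero. Assume that $(\sum_Id_j)^2\ne\sum_Id_j^2$ whenever $|I|\ge2$, and that there is no partition into three neutral sets. Then \eqref{conf} has finitely many solutions up to translation. Their number, with multiplicity, is
\[ (q-1)!-3\sum(|I|-1)!\,(|I^c|-1)!, \]
where the sum is over the unordered partitions $\{I,I^c\}$ into two neutral sets.
\end{lemma}

\begin{proof}
Since $\sum d_jf_j=0$, we have $q-1$ holomorphic equations in $q-1$ unknowns. Consider a sequence of solutions with complex weights of sum zero, converging to nonzero weights that satisfy the first assumption. No points collide. Indeed, for a maximal colliding set $I\ni i$,
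\[ 0=\sum_Id_j(z_j-z_i)f_j=\sum_{j<l\in I}d_jd_l+o(1), \]
which that assumption forbids. If a set $I$ moves away from the other points, then $0=\sum_Id_jf_j=\frac12\sum_Id_j+o(1)$, so $I$ is neutral in the limit.

Call generic the nonzero complex weights of sum zero that satisfy the first assumption and have no proper neutral set. They form a connected set. On it the solutions stay locally in a compact set, so they are finite in number, and this number is constant. We compute it for $(-1,\dots,-1,n)$, with $n=q-1$ and $z_q=0$. There \eqref{conf} says that $p=\prod_{j<q}(z-z_j)$ solves $zp''-(2n+z)p'+np=0$. This is an invertible triangular system for the coefficients of $p$. Its solution has $p(0)\neq0$, and hence simple roots. The number is therefore $(q-1)!$.

Now approximate $d$ by generic weights. A sequence of solutions that does not converge splits into two neutral sets $I,I^c$, each converging to a translating configuration. Use as unknowns the relative positions within each set, and the inverse $w$ of the difference between a point of $I$ and a point of $I^c$. Use as equations all the $f_j$ but one in each set, together with $\sum_Id_jf_j$. They are holomorphic across $w=0$. For the weights $d$, the last one is
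\[ w^3\Big(-2\sum_Id_jz_j\sum_{I^c}d_lz_l+O(w)\Big). \]
For a translating configuration, $\sum d_jz_jf_j=0$ gives $\sum d_jz_j=\sum d_j^2\ne0$, so the bracket does not vanish. The zeros on $\{w=0\}$ are thus isolated, with total multiplicity $3(|I|-1)!(|I^c|-1)!$. The solutions of \eqref{conf} consequently form a compact algebraic set, which is finite, and conservation of multiplicity gives the formula.
\end{proof}

\begin{lemma}\label{alllevels}
Every $N\in\mathcal N$ is the level of an isolated translating configuration. No translating configuration has level $2$.
\end{lemma}

\begin{proof}
Take $d=(M,-m_1,\dots,-m_s)$ with $m_i\ge1$ and $\sum m_i=M$. Lemma \ref{count} applies and gives $s!$ solutions, of level
\[ \frac{M(M+1)}2+\sum_i\frac{m_i(m_i-1)}2 . \]
Parts equal to $1,2,3,4$ contribute $0,1,3,6$ to the last sum. Any integer $j\ge0$ is obtained with $3$'s and at most two $2$'s, of total size at most $j+2$. If $j\ge6$, replacing two $3$'s by a $4$ makes the size at most $j$. For $M\ge7$ we thus obtain all $0\le j\le M$, hence all levels $N\ge28$. The partitions of $M\le6$ give all $N\le27$ except $2,5,8,14,20,26$.

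For the last five values, take respectively
\[ (2,-2,1,-1),\quad(3,-2,-1,1,-1),\quad(4,-3,-1,1,-1),\quad(5,-3,-2,1,-1),\quad(5,-5,1,-1). \]
The first assumption of Lemma \ref{count} is clear for $|I|=2$ and $|I|=q$. If it failed with $|I^c|=1$ or $2$, then $N$ would be of the form $a^2$ or $a^2+ab+b^2$, which is false for $N=2,5,8,14,20,26$. The count is $6-3$ when $q=4$, and at least $24-12$ when $q=5$. Level $2$ forces $d=(1,1,-1,-1)$, for which the count is $6-2\cdot3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levels}]
By Theorem \ref{limit}, $N$ is a positive integer and the energy is as stated. If $N=2$, there is one group of level $2$ or there are two groups of level $1$. These cases are excluded by Lemmas \ref{alllevels} and \ref{twopairs}. Part ii follows from Lemma \ref{alllevels} and Theorem \ref{exist}.
\end{proof}

\section{The functional setting}\label{s4}

The usual energy spaces control the gradient of the phase but not the phase itself, a difficulty discussed in \cite{CP2}. We factor out a phase, as in \cite{LWZ}, and treat the resulting redundancy as a gauge invariance, as one does for magnetic vortices \cite{JT}. Let
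\[ X=\{\xi=(A,w)\in H^1(\R^2,\R^2)\times H^1(\R^2,\C):\ \curl A=0\}, \]
with the $H^1$ norm. The pairs $(\nabla\gamma,\phi)$ with $\gamma,\phi\in C_c^\infty$ are dense in $X$.

Let $U=\prod_jU_j$ be either a single profile, with $c=0$, or a product of translated radial vortices of total degree zero. To $\xi\in X$ we associate
\[ v=e^{i\vartheta}(U+w),\qquad\nabla\vartheta=A, \]
which is defined up to a constant phase. With $u=U+w$, consider the density
\[ \tfrac12|\nabla u+iAu|^2+\tfrac14(1-|u|^2)^2+\tfrac c2\big(J(u)-(1-|u|^2)A\big)\cdot\vec e_2 . \]
Let $S(\xi)$ be the integral of its terms of degree at least two in $\xi$, plus the linear term
\[ S_1(\xi)=\langle(\TW_c)(U),w\rangle+\int A\cdot\Big(J(U)-\sum_jJ(U_j)-\frac c2(1-|U|^2)\vec e_2\Big). \]
Then $S$ is a continuous polynomial on $X$. Since $\dv J(U_j)=0$, for test functions $\gamma,\phi$ we have
\begin{equation}\label{EL}
S'(\xi)(\nabla\gamma,\phi)=\langle(\TW_c)(v),e^{i\vartheta}\phi+i\gamma v\rangle .
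\end{equation}
By density, $S'(\xi)(\nabla\gamma,-i\gamma u)=0$ for all real $\gamma\in H^2$. Let $0\le m\le1$ be smooth and equal to $1$ outside discs of fixed radius around the vortices. We set
\[ \Gamma(\xi)=\dv A+m\Im(\bar Uw),\qquad\widehat S=S+\tfrac12\|\Gamma\|_{L^2}^2 . \]

\begin{lemma}\label{gauge}
Let $\xi$ be a critical point of the sum of $\widehat S$ and of a $C^1$ functional of $|U+w|^2$. Assume that $m\Re(\bar Uu)\ge m/4-\mathcal V$, with $\|\mathcal V\|_{L^2}$ small in terms of the measure of $\{m\ne1\}$. Then $\Gamma(\xi)=0$.
\end{lemma}

\begin{proof}
The derivative in the direction $(\nabla\gamma,-i\gamma u)$ gives $\int\Gamma(\xi)(\Delta-m\Re(\bar Uu))\gamma=0$ for all $\gamma\in H^2$. The opposite of this operator is coercive on $H^1$, so it maps $H^2$ onto $L^2$.
\end{proof}

\begin{lemma}\label{hess}
For $\xi'=(A',w')\in X$,
\[ \widehat S''(\xi)(\xi',\xi')=\|\xi'\|_X^2+\int\Re(\bar Uw')^2+B_\xi(\xi'). \]
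Here $B_\xi(\xi')$ is a finite sum of integrals of a coefficient, times a component of $\xi'$, times a component of $\xi'$ or $\nabla\xi'$. Each coefficient either contains a factor of $\xi$ or $\nabla\xi$, or is bounded by $K(c+|\nabla U|+|1-|U|^2|+1-m)$. In particular, $B_\xi$ is weakly continuous when $U$ is a single profile.
\end{lemma}

\begin{proof}
Suppose first that $\xi=0$, $c=0$ and $m=1$. We integrate the cross term of $\Gamma^2$ by parts and use $\|\dv A'\|_2=\|\nabla A'\|_2$. This gives
\[ B_0(\xi')=\int4A'\cdot\Im(\overline{w'}\nabla U)-(1-|U|^2)(|A'|^2+2|w'|^2). \]
The terms due to $c$, to $1-m$ and to the cubic and quartic parts of $S$ contain at most one derivative, and have the stated form. Weak continuity follows from Rellich's theorem.
\end{proof}

\section{Compactness of the set of profiles}\label{s5}

Here $c=0$ and we prove Proposition \ref{compact}. We denote by $\cL_U$ the linearization of $(\TW_0)$ at $U$. The notation $\cO(f)$ stands for a bound $O(f)$ that may be differentiated, each derivative gaining a factor $1/r$.

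Give weight $1$ to $\nabla\theta$, weight $2$ to $1-\rho$, and weight $1$ to each further derivative. We write $\cR_p$ for a sum of monomials of weight at least $p$, with coefficients that are smooth functions of these quantities. By Lemma \ref{reg}, $\cR_p=\cO(r^{-p})$. Its values for two solutions differ by $\cO(r^{-p})$ times the local size of $|\varphi|+|\sigma|$. With $W=\nabla\theta\cdot\nabla\theta$, system \eqref{hydro} gives
\begin{equation}\label{closed}
\rho^2=1-W-\tfrac12\Delta W+\cR_6,\qquad\Delta\theta=\dv(W\nabla\theta)+\cR_6 .
\end{equation}

\subsection{The far field and an analytic family}

\begin{lemma}\label{far}
Let $(\rho,\theta)$ be a possibly complex solution of \eqref{hydro} for $r=|x|\ge R_0$, with $|\Xi|\le\delta_0$. Assume that $\theta-d\omega$ is single valued, and that its gradient and $1-\rho$ are in $L^2$. Then
\[ \theta=d\omega+\kappa_0+\sum_{1\le|n|\le3}\kappa_nr^{-|n|}e^{in\omega}+\cO(r^{-4}\ln r), \]
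with bounds depending only on $d$, $R_0$ and these $L^2$ norms.
\end{lemma}

\begin{proof}
Let $\nabla\phi\in L^2$ and $\Delta\phi=\cO(r^{-p-2}\ln^sr)$. By Fourier series, $\phi$ is the sum of a constant, of decaying harmonics of order less than $p$, and of $\cO(r^{-p}\ln^{s+1}r)$. We apply this to $\theta-d\omega$, first with $(p,s)=(2,0)$. The expression $\dv(W\nabla\theta)$ vanishes on all translates of $d\omega$, so its linearization at $d\omega$ vanishes on $r^{-1}e^{\pm i\omega}$. We may thus take $(p,s)=(4,1)$, and then $(4,0)$.
\end{proof}

For a real solution with $d\ne0$, there is a unique choice of origin, its \emph{centre}, for which $\kappa_{\pm1}=0$. In a complex coordinate $z$ with this origin, we define $\alpha$ and $\beta$ by
\begin{equation}\label{multipole}
\theta=\kappa_0+\Im\Big(d\log z-\frac{\alpha}{2z^2}-\frac{\beta}{3z^3}\Big)+\cO(r^{-4}\ln r).
\end{equation}
The centre, $\alpha$ and $\beta$ are polynomials in the $\kappa_n$.

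Now fix a profile $U$ and take $m=1$. By Lemma \ref{hess}, $\widehat S''(0)$ is a self-adjoint Fredholm operator. An element $(\nabla\vartheta,w)$ of its kernel has $\Gamma=0$, as in Lemma \ref{gauge}, and $\psi=w+i\vartheta U$ solves $\cL_U\psi=0$.

We claim that this element is zero if $\Re(\bar Uw)=0$. In that case $\psi=i\gamma U$ outside a disc, with $\nabla\gamma\in L^2$, $\dv(|U|^2\nabla\gamma)=0$ and $J(U)\cdot\nabla\gamma=0$. So $\gamma$ is constant on the distant streamlines of $J(U)$, which are closed curves. Having finite energy, it is constant outside one of them. By unique continuation $\psi=i\gamma_0U$ everywhere. Then $\Gamma=0$ reads $(\Delta-|U|^2)(\vartheta-\gamma_0)=0$, which proves the claim.

We can therefore choose real functions $h=(h_a)$ in $C_c^\infty$ such that $\xi\mapsto(\langle h_aU,w\rangle)_a$ is an isomorphism on the kernel. Consider the system in $(\xi,\lambda)$
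\begin{equation}\label{border}
\widehat S'(\xi)=\sum_a\lambda_aD_a'(\xi),\qquad D_a(\xi):=\frac12\int h_a(|U+w|^2-|U|^2)=t_a .
\end{equation}
Its linearization at $(0,0)$ has index zero. It is injective, because pairing with the kernel first gives $\lambda=0$.

\begin{lemma}\label{family}
For small $t$ there are functions $U_t$, with $U_0=U$ up to a phase, and a real analytic function $g(t)$, such that
\[ (\TW_0)(U_t)=(\lambda\cdot h)U_t,\qquad\lambda=\nabla g(t),\qquad\frac12\int h(|U_t|^2-|U|^2)=t. \]
They satisfy \eqref{multipole} with $\kappa_0=0$. The centre, $\alpha(t)$ and $\beta(t)$ are real analytic, and \eqref{multipole} may be differentiated in $t$. The fluxes of $J(U_t)$ and $T(U_t)$ through large circles vanish.
\end{lemma}

\begin{proof}
The implicit function theorem solves \eqref{border} holomorphically on a complex ball, in the complexification of $X$. Set $g(t)=\widehat S(\xi(t))$. Lemma \ref{gauge} and \eqref{EL} give the equation. Since $\Gamma=0$ and $\curl A=0$, the system for $\xi$ is elliptic, so $\xi(t)$ is also small in $C^2(\R^2)$. Outside a fixed disc, $\rho_t$ and $\nabla\theta_t$ are analytic expressions in $\xi(t)$ and $\nabla w(t)$. They extend to complex $t$, and they satisfy the assumptions of Lemma \ref{far} uniformly. Each $\kappa_n$ is then a uniform limit of holomorphic functions, and Cauchy's estimates apply to the remainder. Finally, $J(U_t)$ is divergence free, and $T(U_t)=O(r^{-2})$ is divergence free outside the support of $h$.
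\end{proof}

\subsection{Comparison near one vortex}

Apply Steps 1 and 2 of subsection \ref{s22} to a sequence $u$ of profiles of fixed degree. If $q=1$, Lemmas \ref{reg} and \ref{far} hold uniformly and give uniform convergence. We therefore suppose that $q\ge2$ and look for a contradiction. Set
\[ \Lambda=\min_{j\ne l}|x_j-x_l|\to\infty,\qquad L=\ln\Lambda . \]

Fix $j$, and let $U$, of degree $d=d_j$, be the limit of $u(x_j+\cdot)$. Define $t=t_j=\frac12\int h(|u(x_j+\cdot)|^2-|U|^2)$, which tends to $0$. We place $U_t$ at $x_j$, and take its centre as the origin of the coordinate $z=re^{i\omega}$. We enlarge $R_0$ so that $B(0,R_0)$ contains the support of $h$. We choose the phase of $u$ so that $u-U_t\to0$ locally and $u-U_t$ is orthogonal to $iU_t$ in $L^2(B(0,R_0))$. For $R_0\le r\le\Lambda/2$, let $\varphi=\theta-\theta_t$ and $\sigma=\rho-\rho_t$.

In this annulus $\nabla\theta=\cO(1/r)$ and $\Delta\theta=\cO(r^{-4})$. The mean of $\partial_r\theta$ on circles is $O(r^{-3})$, because $J$ has no flux. Hence
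\begin{equation}\label{crude}
\theta=d\omega+\text{const}+\cO(1/r+r/\Lambda),
\end{equation}
and $\varphi$ is bounded.

\begin{lemma}\label{inner}
We have $|\lambda|\le K\Lambda^{-2}$, and $u-U_t=O(\Lambda^{-2})$ in $C^1_{\rm loc}$. For $3R_0\le r\le\Lambda/6$,
\begin{equation}\label{phiexp}
\sigma=\cO(\Lambda^{-2}),\qquad\varphi=\Im\sum_{n\ge1}a_nz^n+\varphi_0(r)+\cO(\Lambda^{-2}),
\end{equation}
where $\varphi_0=\cO(\Lambda^{-2}\ln r)$, $|a_1|\le K\Lambda^{-2}$ and $|a_n|\le K(4/\Lambda)^n$. Furthermore,
\begin{equation}\label{teq}
\nabla g(t)=2\pi\Re\big(a_2\nabla\alpha(t)+a_3\nabla\beta(t)\big)+O(\Lambda^{-4}L).
\end{equation}
\end{lemma}

\begin{proof}
\step1{The estimates.}
For a constant $K_0$ chosen below, let $\delta\ge K_0\Lambda^{-2}$ be the smallest number such that
\[ |\lambda|\le\delta,\qquad|u-U_t|\le\delta\ \ (r\le R_0),\qquad|\varphi|+|\sigma|\le\delta r^{3/2}+K_0\Lambda^{-2}r^2\ \ (R_0\le r\le\Lambda/2). \]
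It is bounded. For $2R_0\le r\le\Lambda/4$, \eqref{diff} gives $\sigma=\cO(\delta)$ and $\Delta\varphi=\cO(\delta r^{-2})$. The vanishing of the fluxes shows that the mean $\varphi_0$ of $\varphi$ is $\cO(\delta\ln r)$. The nonradial part of the Poisson equation has a solution $\cO(\delta)$. What remains of $\varphi$ is harmonic with zero mean, is bounded, and is $O(\delta)$ for $2R_0\le r\le4R_0$. Its Laurent series gives \eqref{phiexp} and the stated bounds, with $\delta$ in place of $\Lambda^{-2}$. In particular
\[ |\varphi|+|\sigma|\le K\delta r+K_1\Lambda^{-2}r^2\qquad(R_0\le r\le\Lambda/2), \]
where $K_1$ does not depend on $K_0$. We take $K_0=K_1$. It remains to prove $\delta\le K\Lambda^{-2}$.

Suppose that $\delta\Lambda^2\to\infty$. Then one of the three inequalities defining $\delta$ is an equality, at a bounded value of $r$. So $(u-U_t,\lambda)/\delta$ converges locally to some $(\psi,\lambda')\ne0$ with
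\[ \cL_U\psi=(\lambda'\cdot h)U,\qquad\langle h_aU,\psi\rangle=0,\qquad\psi\perp iU\ \text{ in }L^2(B(0,R_0)). \]
The corresponding variations of the phase and modulus satisfy $\varphi'=\cO(r)$, $\sigma'=\cO(1/r)$ and $\Delta\varphi'=\cO(r^{-3})$. As the linearized current has no flux, $\varphi'=\mathbf v\cdot x+\text{const}+\cO(r^{-1}\ln r)$ for some $\mathbf v\in\R^2$. The flux of the linearized stress tensor vanishes too, and it tends to $2\pi d\,\mathbf v^\perp$ on large circles. Thus $\mathbf v=0$, and \eqref{diff} gives $\sigma'=\cO(r^{-3}\ln r)$.

Extend $\varphi'$ to a smooth function $\vartheta$ on $\R^2$. Then $(\nabla\vartheta,\psi-i\vartheta U)\in X$, and adding an $H^2$ function to $\vartheta$ makes $\Gamma$ vanish. We obtain a solution of the linearization of \eqref{border}. Therefore $\lambda'=0$ and $\psi\in\R\,iU$, so $\psi=0$, a contradiction.

\step2{Proof of \eqref{teq}.}
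Let a dot denote the derivative with respect to $t_a$ of the family $U_t$, translated so that its centre stays at $0$. The flux of $T(U_t)$ is zero, so $\langle(\lambda\cdot h)U_t,\nabla U_t\rangle=0$. Consequently
\[ \langle(\lambda\cdot h)U_t,\dot U_t\rangle=\lambda_a,\qquad\cL_{U_t}\dot U_t=(\dot\lambda\cdot h)U_t+O(|\lambda|). \]
On $B(0,3R_0)$ we have $\cL_{U_t}(u-U_t)=-(\lambda\cdot h)U_t+O(\Lambda^{-4})$. The choice of $t$ gives $\langle hU_t,u-U_t\rangle=O(\Lambda^{-4})$. Green's formula then yields $\lambda_a=\mathcal W(3R_0)+O(\Lambda^{-4})$, where
\[ \mathcal W(R)=\int_{r=R}(\rho^2\partial_r\theta-\rho_t^2\partial_r\theta_t)\dot\theta_t-\varphi\,(\rho_t^2\partial_r\theta_t)^{\displaystyle\cdot}+\dot\rho_t\partial_r\sigma-\sigma\partial_r\dot\rho_t . \]
Regard $e$ as a function of $Y=(\rho,\nabla\rho,\nabla\theta)$. By the equations, $\mathcal W$ is the flux of a field whose divergence is
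\[ \big(e'(Y)-e'(Y_t)-e''(Y_t)(Y-Y_t)\big)\cdot\dot Y_t=O\big(|\dot\rho_t|(|\nabla\varphi|^2+\sigma^2)+|\nabla\dot\theta_t|(|\sigma||\nabla\varphi|+\sigma^2)\big). \]
Here $\dot\theta_t=\cO(r^{-2})$, so $\dot\rho_t=\cO(r^{-4})$ by \eqref{diff}, and $\nabla\varphi=O(\Lambda^{-2}r)$. The divergence is thus $O(\Lambda^{-4}r^{-2})$, and
\[ \lambda_a=\mathcal W(\Lambda/8)+O(\Lambda^{-4}L)=\int_{r=\Lambda/8}(\dot\theta_t\partial_r\varphi-\varphi\partial_r\dot\theta_t)+O(\Lambda^{-4}L). \]
Inserting \eqref{multipole} and \eqref{phiexp} gives \eqref{teq}.
\end{proof}

\subsection{The equilibrium of the forces}

We remove the term $\dv(W\nabla\theta)$ from \eqref{closed} by a change of variables. It is the analogue of the classical reduction of a Chaplygin gas to an incompressible flow.

Since $T$ is symmetric and divergence free, there is a map $\zeta:\R^2\to\C$ with
\[ D\zeta=(1-\operatorname{tr}T)\,\mathrm{Id}+T . \]
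A profile satisfies $|\nabla u|^2\le\eta$, because $(\Delta-2|u|^2)(|\nabla u|^2-\eta)\ge0$ (see \cite{CLWY}). Hence $D\zeta\ge\frac12\mathrm{Id}$, and $\zeta$ is a uniformly bi-Lipschitz diffeomorphism.

Far from the vortices, up to $\cR_6$, the matrix $D\zeta$ has the eigenvalue $1+W/2-W^2/4$ along $\nabla\theta$ and the eigenvalue $1-W/2+3W^2/4$ along $\nabla^\perp\theta$. In the variable $\zeta$, the gradient of $\theta$ is $(D\zeta)^{-1}\nabla\theta$, and the field $D\zeta\,J/\det D\zeta$ is divergence free. By \eqref{closed},
\begin{equation}\label{flux}
\frac{D\zeta\,J}{\det D\zeta}=\nabla_\zeta\theta-\tfrac12(3W^2+\Delta W)\nabla\theta+\cR_7 .
\end{equation}
Let $F=2i\partial_\zeta\theta$. Taking the divergence of \eqref{flux}, and inverting $D\zeta$, we find
\begin{equation}\label{dbar}
\partial_{\bar\zeta}F=\frac i2H,\quad H=\tfrac12\dv\big((3W^2+\Delta W)\nabla\theta\big)+\cR_8,\qquad d\bar z=d\bar\zeta+\tfrac12F^2d\zeta+\cR_6 .
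\end{equation}
For distinct points $\zeta_j$, define
\[ s_j=-\sum_{l\ne j}\frac{d_l}{(\zeta_j-\zeta_l)^2},\qquad s_j'=2\sum_{l\ne j}\frac{d_l}{(\zeta_j-\zeta_l)^3}. \]

\begin{lemma}\label{outer}
There are points $\zeta_j=\zeta(x_j)+O(1)$ such that, at distance $r\ge\Lambda/8$ from the centres, $F=F_0+O(\Lambda^{-4}/r)$, where
\[ F_0=\sum_j\frac{d_j}{\zeta-\zeta_j}+\frac{\tilde\alpha_j}{(\zeta-\zeta_j)^3}+\frac{\beta_j(t_j)}{(\zeta-\zeta_j)^4},\qquad\tilde\alpha_j=\alpha_j(t_j)+9d_j^4L\,\overline{s_j}. \]
Moreover, at the $j$-th vortex, $2a_2=s_j+O(\Lambda^{-4})$ and $6a_3=s_j'+O(\Lambda^{-5})$.
\end{lemma}

\begin{proof}
\step1{The moments of $F$ around one vortex.}
The same construction applies to $U_t$ for $r\ge R_0$, because $T(U_t)$ has no flux. It gives $\zeta_t$, $F_t$ and $H_t$. By \eqref{multipole} we can normalize $\zeta_t=z(1+\frac{d^2}{2r^2})+\cO(r^{-3})$, and then
\[ F_t=d\zeta_t^{-1}+\alpha\zeta_t^{-3}+\beta\zeta_t^{-4}+O(r^{-5}\ln r). \]
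By Lemma \ref{inner}, there is a constant $\zeta_j$ with $\zeta-\zeta_j-\zeta_t=\cO(\Lambda^{-2}r)$. Set
\[ M_n=\frac1{2\pi i}\oint_{r=\Lambda/16}(\zeta-\zeta_j)^nF\,d\zeta=\frac1{2\pi i}\oint_{r=3R_0}(\zeta-\zeta_j)^nF\,d\zeta+\frac i{2\pi}\int_{3R_0\le r\le\Lambda/16}(\zeta-\zeta_j)^nH\det D\zeta\,dx . \]
By \eqref{flux}, $M_0=d+O(\Lambda^{-4})$. As $H_t=O(r^{-6})$, the analogous moments of $U_t$ for $n=1,2,3$ are $0$, $\alpha$ and $\beta$, up to $O(\Lambda^{n-4})$. We subtract the two formulas and use $H-H_t=O(\Lambda^{-2}r^{-4})$. This gives $M_1=O(\Lambda^{-2})$, $M_3=\beta+O(\Lambda^{-1})$ and
\[ M_2=\alpha+\frac i{2\pi}\int_{3R_0\le r\le\Lambda/16}z^2(H-H_t)\,dx+O(\Lambda^{-2}). \]

Now linearize $H$ at $\theta=d\omega$ in the direction $\phi=\Im(a_2z^2)$. We have $W=d^2/r^2$, with variation $2d\,\partial_\omega\phi/r^2$. The variation of $\frac32\dv(W^2\nabla\theta)$ is $\frac32(-8-16)d^4\phi/r^6$. That of $\frac12\dv(\Delta W\nabla\theta)$ is $\frac12(-32+32)d^2\phi/r^6=0$. With \eqref{crude} and \eqref{phiexp}, we obtain
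\[ H-H_t=-36\,d^4r^{-6}\Im(a_2z^2)+O\big(\Lambda^{-2}r^{-4}(1/r+r/\Lambda)\big). \]
Since $\int_0^{2\pi}z^2\Im(a_2z^2)\,d\omega=i\pi\overline{a_2}\,r^4$,
\begin{equation}\label{M2}
M_2=\alpha+18\,d^4L\,\overline{a_2}+O(\Lambda^{-2}).
\end{equation}
We finally move $\zeta_j$ by $O(\Lambda^{-2})$ so that $M_1=0$. The other estimates are unchanged.

\step2{The outer expansion.}
Apply the Cauchy--Pompeiu formula to $F$ outside the $q$ circles of radius $\Lambda/16$. The area term is $O(\Lambda^{-4}/r)$. The $j$-th boundary term is
\[ \sum_{n=0}^3\frac{M_n}{(\zeta-\zeta_j)^{n+1}}+\frac1{2\pi i(\zeta-\zeta_j)^4}\oint\frac{(\zeta'-\zeta_j)^4F(\zeta')}{\zeta-\zeta'}\,d\zeta' . \]
In the annulus around the vortex, \eqref{crude} gives $H=O(r^{-6}(1/r+r/\Lambda))$, so $r^4H$ has bounded integral there. Moving the contour to the radius $3R_0$, we see that the last term is $O(|\zeta-\zeta_j|^{-5})$.

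In particular $F=\sum_ld_l/(\zeta-\zeta_l)+O(\Lambda^{-3})$ on the circle $|z|=\Lambda/8$. There $\zeta-\zeta_j=z+\cO(1/\Lambda)$, and hence
\[ 2i\partial_z\varphi=\sum_{l\ne j}\frac{d_l}{z+\zeta_j-\zeta_l}+O(\Lambda^{-3}). \]
Comparison with \eqref{phiexp} gives $a_2$ and $a_3$. Inserting $a_2$ in \eqref{M2} completes the proof.
\end{proof}

We now introduce a function of the independent variables $(\zeta_j)$, $(t_j)$ and $L$:
\[ \Phi=\sum_jg_j(t_j)-2\pi\sum_{j<l}d_jd_l\ln|\zeta_j-\zeta_l|-\pi\sum_j\Re\Big(\alpha_j(t_j)s_j+\frac13\beta_j(t_j)s_j'\Big)-\frac{9\pi}2L\sum_jd_j^4|s_j|^2 . \]
For a proper nonempty set of indices $I$, let $R_I=\min_{j\in I,\,l\notin I}|\zeta_j-\zeta_l|$.

\begin{lemma}\label{almost}
There are $K,\kappa>0$ such that, along the sequence and for every $I$,
\begin{equation}\label{system}
\Big|\sum_{j\in I}\nabla_{\zeta_j}\Phi\Big|\le\frac{K}{\Lambda^4R_I},\qquad|\nabla_t\Phi|\le\frac{KL}{\Lambda^4},\qquad\frac\kappa{\Lambda^4}\le-\partial_L\Phi\le\frac K{\Lambda^4}.
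\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from \eqref{teq} and Lemma \ref{outer}.

For the first one, integrate the last identity of \eqref{dbar} over the boundary of $\bigcup_{j\in I}B(\zeta_j,R_I/2)$. By Lemma \ref{outer}, $\sum_I\operatorname{Res}_{\zeta_j}F_0^2=O(\Lambda^{-4}/R_I)$. Freeze $\tilde\alpha_j$ and $\beta_j$, and set
\[ \mathcal P=\sum_{j<l}d_jd_l\log(\zeta_j-\zeta_l)+\sum_j\Big(\frac12\tilde\alpha_js_j+\frac16\beta_js_j'\Big). \]
The differential of $\Phi$ in $\zeta$ is $-2\pi\Re\,d\mathcal P$. Expanding the square, $\operatorname{Res}_{\zeta_j}F_0^2$ equals $2\partial_{\zeta_j}\mathcal P$, plus terms that are bilinear in the coefficients $\tilde\alpha,\beta$ of two different vortices. In the sum over $I$ these terms cancel if both vortices are in $I$, and they are $O(R_I^{-5})$ otherwise.

It remains to bound $\Lambda^2\max|s_j|$ from below. Rescale by $\Lambda$ around two points at distance of order $\Lambda$. The points that stay bounded converge to at least two distinct points $z_j$. Let $f=\sum d_j/(z-z_j)$, the sum being over these points. The first bound for $I=\{j\}$ shows that $f-d_j/(z-z_j)$ vanishes at $z_j$. If all the $\Lambda^2s_j$ tended to zero, it would vanish there to second order. Then $f^n=\sum d_j^n/(z-z_j)^n$ for $n=2,3$. At infinity this gives $D^2=\sum d_j^2$ and $D^3=\sum d_j^3$, where $D=\sum d_j$. This is impossible, since $|\sum d_j^3|\le D^2\max|d_j|<|D|^3$.
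\end{proof}

\subsection{End of the proof of Proposition \ref{compact}}

We use globally subanalytic sets and functions, which we call definable \cite{DM}. A \emph{tail} is a set $\{(\Lambda,L):L>L_0,\ \Lambda>L^p\}$. We need three standard facts.
\begin{itemize}
\item A definable subset of $\R^2$ contains a tail or is disjoint from one. This follows from cell decomposition and the polynomial growth of definable functions.
\item A projection of a definable set is definable, and admits a definable section.
\item On some tail, a definable function of $(\Lambda,L)$ is $C^1$ and monotone in each variable. By the preparation theorem \cite{LR}, it is there either zero or comparable in absolute value to a monomial $\Lambda^aL^b$.
\end{itemize}

Fix a small $\varepsilon>0$. The set of $(\Lambda,L,\zeta,t)$ that satisfy \eqref{system} and $|t|\le\varepsilon$ is definable. Indeed, the derivatives of $\Phi$ are rational in $(\zeta,\bar\zeta,L)$, with coefficients analytic in $t$. Its projection contains points $(\Lambda,\ln\Lambda)$ with $\Lambda\to\infty$. It thus meets every tail, and so contains one. Choose a definable section $(\zeta,t)(\Lambda,L)$ on a tail, and let $\Psi(\Lambda,L)$ be the value of $\Phi$ on it.

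We shrink the tail so that the third fact applies to the coordinates of $t$ and of all the $\zeta_j-\zeta_l$. Along a segment parallel to an axis, $t$ has variation at most $K\varepsilon$. Also $|d(\zeta_j-\zeta_l)|\le\varpi\,|\zeta_j-\zeta_l|$, where the integral of $\varpi$ is bounded on every such segment along which $\Lambda$ or $L$ doubles.

The contribution of $\zeta$ to $d\Psi$ is at most $K\Lambda^{-4}\varpi$. To see this, order the real parts of the $d\zeta_j$ and sum by parts, using $\sum_j\nabla_{\zeta_j}\Phi=0$. Each gap between consecutive values separates a set $I$ from its complement, so it is at most $\varpi R_I$, and \eqref{system} applies. The imaginary parts are treated alike.

Below, $K'$ may depend on the section, while $K$ does not depend on $\varepsilon$. Summing over dyadic intervals, we find that $\Psi(\infty,L)=\lim_{\Lambda\to\infty}\Psi(\Lambda,L)$ exists and that
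\[ \Lambda^4|\Psi(\Lambda,L)-\Psi(\infty,L)|\le K'+K\varepsilon L . \]
Integrating from $L$ to $2L$ at a fixed large $\Lambda$, we find
\[ \kappa L-K'-K\varepsilon L\le\Lambda^4\big(\Psi(\Lambda,L)-\Psi(\Lambda,2L)\big)\le K'+KL . \]
Letting $\Lambda\to\infty$ shows that $\Psi(\infty,L)=\Psi(\infty,2L)$. The two displays then give $\kappa L\le K'+K\varepsilon L$ for all large $L$. This is false when $K\varepsilon<\kappa$. Hence $q=1$. \qed

\section{Construction of the travelling waves}\label{s6}

\subsection{The degree of the set of profiles}

Fix $d\ne0$, and a smooth function $\nu$ that is positive on $[0,\frac12)$ and zero on $[\frac12,\infty)$. Let $\cM_d$ be the set of profiles of degree $d$ normalized by
\[ u/V_d\to1\ \text{ at infinity},\qquad\int x\,\nu(|u|^2)\,dx=0 . \]
By Proposition \ref{compact} it is compact, and the proof shows that \eqref{symbol} and Lemma \ref{far} hold uniformly on it. Choose $R$ such that $|u|^2\ge3/4$ and $|u/V_d-1|\le1/10$ for $r\ge R$ and all $u\in\cM_d$.

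We use section \ref{s4} with $U=V_d$ and a radial function $m$, equal to $0$ for $r\le R$ and to $1$ for $r\ge2R$. Let $\chi_R\in C_c^\infty$ be radial and equal to $1$ for $r\le2R$. Define
\[ C(\xi)=\int\chi_R\,x\,\nu(|U+w|^2)\,dx,\qquad S_d=\widehat S+\tfrac12|C|^2 . \]
The functional $S_d$ is smooth. It is invariant under the circle action on $X$ induced by $u\mapsto e^{-id\phi}u(e^{i\phi}\cdot)$.

For $u\in\cM_d$, let $\mu=\arg(u/V_d)$ for $r\ge R$. The pair $\xi=(\nabla\vartheta,e^{-i\vartheta}u-V_d)$ has $\Gamma(\xi)=0$ if and only if
\[ \Delta\vartheta+m|uV_d|\sin(\mu-\vartheta)=0 . \]
The constants $\pm\sup|\mu|$ are super- and subsolutions. By the maximum principle, the resulting solution is the only bounded one with $|\mu-\vartheta|\le1$ for $r\ge R$. Since $\mu=\cO(1/r)$, comparison and local estimates give $|\vartheta-\mu|\le Kr^{-3}$ and $|\xi|+|\nabla\xi|\le Kr^{-2}$. In this way we identify $\cM_d$ with a compact invariant subset of $X$. It consists of critical points of $S_d$, and $V_d$ corresponds to $0$.

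\begin{lemma}\label{isol}
All the critical points of $S_d$ in a neighbourhood of $\cM_d$ belong to $\cM_d$. The form $S_d''(0)$ is positive definite on the subspace fixed by the circle action. If $|d|\le3$, then $0$ is an isolated critical point.
\end{lemma}

\begin{proof}
Let $\xi$ be a critical point near $\cM_d$. By Lemma \ref{gauge} and \eqref{EL}, $\Gamma=0$ and
\[ (\TW_0)(v)=-2(C\cdot x)\chi_R\nu'(|v|^2)v. \]
So $v$ is smooth. For a cutoff $\chi$ equal to $1$ on the support of $\chi_R$, \eqref{force} gives
\begin{equation}\label{MC}
\fF(v,\chi)=\mathbf MC,\qquad\mathbf M=\int D(\chi_Rx)\,\nu(|v|^2).
\end{equation}
On $\cM_d$ the matrix $\mathbf M$ is a positive multiple of the identity, so it is invertible nearby. The energy of $v$ on dyadic annuli is bounded, so the left-hand side tends to zero when $\chi$ is dilated. Thus $C=0$, and $v$ is a profile of degree $d$. By elliptic regularity, $w$ is uniformly close to the second component of an element of $\cM_d$. Hence $v$ is normalized, after a change of phase, and $\vartheta$ is the solution selected above. This means that $\xi\in\cM_d$.

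A fixed element is $\xi=(A,V_d(\sigma+i\gamma))$, with $A$, $\sigma$ and $\gamma$ radial. For it,
\[ S_d''(0)(\xi,\xi)\ge\int|V_d|^2\big(|\nabla\sigma|^2+|A+\nabla\gamma|^2\big)+2|V_d|^4\sigma^2+\Gamma(\xi)^2 . \]
This is an identity when $w$ has compact support away from the origin, and it extends by density and Fatou's lemma. If the right-hand side vanishes, then $\sigma=0$, $A=-\nabla\gamma$ and $(\Delta-m|V_d|^2)\gamma=0$, so $\xi=0$.

Finally, let $(\nabla\vartheta,w)$ be in the kernel of $S_d''(0)$, and $\psi=w+i\vartheta V_d$. Then $\Gamma=0$, and the linearization of \eqref{MC} gives $C'(0)\xi=0$. Thus $\cL_{V_d}\psi=0$. At infinity, the phase variation of $\psi$ has a square integrable gradient, and its Laplacian is $O(r^{-4})$ by \eqref{diff}. So $\psi$ is bounded. For $|d|\le3$ it is a combination of $\partial_1V_d$, $\partial_2V_d$ and $iV_d$ \cite{PR,DLMWY}. The condition $C'(0)\xi=0$ removes the translations, and then $\Gamma=0$ gives $\xi=0$.
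\end{proof}

From now on, when $|d|\le3$, we replace $\cM_d$ by $\{0\}$.

By Lemma \ref{hess} and compactness, there are a small $\delta>0$ and a finite dimensional subspace $Y_d\subset X$ such that
\begin{equation}\label{coer}
S_d''(\xi)\ge\tfrac12\ \text{ on }Y_d^\perp\qquad\text{if }\operatorname{dist}(\xi,\cM_d)\le3\delta .
\end{equation}
We take $\delta$ small enough for Lemma \ref{isol} to apply in this neighbourhood. We take $Y_d$ invariant, made of compactly supported elements, and so large that $\cM_d$ lies within $\delta'\ll\delta$ of it. Let $O_d\subset Y_d$ be the open $\delta'$-neighbourhood of the projection of $\cM_d$.

For $y\in\overline{O_d}$ we have $\|S_d'(y)\|\le K\delta'$. By \eqref{coer}, the restriction of $S_d$ to $y+Y_d^\perp$ has a unique critical point $\xi_d(y)$ within distance $\delta$ of $y$. It depends smoothly and equivariantly on $y$. We set
\[ \Theta_d(y)=\nabla S_d(\xi_d(y))\in Y_d . \]

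\begin{lemma}\label{degree}
The map $\Theta_d$ does not vanish on $\partial O_d$, and $\deg(\Theta_d,O_d,0)=1$.
\end{lemma}

\begin{proof}
If $\Theta_d(y)=0$, then $\xi_d(y)\in\cM_d$, so $y\in O_d$. The Brouwer degree of a map that commutes with a linear circle action equals the degree of its restriction to the fixed subspace \cite{IV}. A fixed zero corresponds to a profile $f(r)e^{id\omega}$, that is, to $V_d$. The restriction therefore vanishes only at $0$, where its differential is positive definite by Lemma \ref{isol}.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}

We keep $z_q$ fixed, and let $(z_1,\dots,z_{q-1})$ vary in a small closed ball $\mathcal Z$ around the given configuration. Since $\sum d_jf_j=0$, the holomorphic map $(f_1,\dots,f_{q-1})$ vanishes only at the centre of $\mathcal Z$. Its degree is therefore positive.

Set $x_j=z_j/c$ and $U=\prod_jV_{d_j}(\cdot-x_j)$. Let $m$ be the product of the translates of the previous cutoffs, and let $C_j$ be the functional $C$ centred at $x_j$. We look for a critical point of
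\[ S_c=\widehat S+\frac12\sum_j|C_j|^2 . \]
As $c\to0$, $U(x_j+\cdot)$ converges locally to $e^{i\gamma_j(z)}V_{d_j}$, where $e^{i\gamma_j(z)}$ is continuous in $z$. Let $\tau_j(A,w)=(A,e^{i\gamma_j}w)(\cdot-x_j)$, which is an isometry of $X$. For small $c$, the sum $Y=\bigoplus\tau_jY_{d_j}$ is orthogonal. All limits below are uniform in $(z,y)\in\mathcal Z\times\prod\overline{O_{d_j}}$.

\step1{Reduction to finite dimension.}
The functions $(\TW_0)(U)$ and $J(U)-\sum J(U_j)$ are bounded by
\[ K\sum_{j\ne l}(1+|x-x_j|)^{-1}(1+|x-x_l|)^{-1}. \]
Since the total degree is zero, $\|\nabla U\|_2^2\le K\ln(1/c)$. Hence $\|S_1\|_{X^*}\le Kc\sqrt{\ln(1/c)}$.

Let $\xi_0=\sum\tau_j\xi_{d_j}(y_j)$. The other terms of $S_c'$ vanish at $0$ and are uniformly Lipschitz on bounded sets. Near $x_j$, their coefficients converge to those of $S_{d_j}'$. Approximating the compact families $\xi_{d_j}(y_j)$ by compactly supported elements, we obtain
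\[ \nabla S_c(\xi_0)=\sum_j\tau_j\Theta_{d_j}(y_j)+o(1). \]

Next, $S_c''(\xi_0)\ge\frac14$ on $Y^\perp$ for small $c$. Indeed, take unit vectors $\xi'\in Y^\perp$ along a sequence $c\to0$ on which $(z,y)$ converges. Let $\xi_j'\in Y_{d_j}^\perp$ be weak limits of $\tau_j^{-1}\xi'$, so that $\sum\|\xi_j'\|^2\le1$. By Lemma \ref{hess}, the lower order terms converge to the sum of their values at the $\xi'_j$. Fatou's lemma applies to the term $\Re(\bar Uw')^2$. With \eqref{coer},
\[ \liminf S_c''(\xi_0)(\xi',\xi')\ge1+\sum_j\Big(S_{d_j}''(\xi_{d_j}(y_j))(\xi_j',\xi_j')-\|\xi_j'\|^2\Big)\ge\frac12 . \]

The third derivatives of $S_c$ are bounded on bounded sets. The contraction principle thus gives $\xi=\xi_0+o(1)$ in $\xi_0+Y^\perp$, continuous in $(z,y)$, such that
\[ \nabla S_c(\xi)=\sum_j\tau_j\Theta_j^c(z,y),\qquad\Theta_j^c(z,y)=\Theta_{d_j}(y_j)+o(1)\in Y_{d_j}. \]

\step2{The forces.}
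Let $v$ be associated with $\xi$, and let $\chi_j$ be a cutoff at scale $1/c$ that isolates $x_j$. On the support of $\nabla\chi_j$, $\xi$ tends to zero in $H^1$. There, $T(v)-(b\otimes b-\frac12|b|^2\mathrm{Id})\to0$ in $L^1$ and $J(v)-b\to0$ in $L^1+L^2$. By \eqref{pvforce},
\[ f_j^c(z,y):=\frac{\overline{\fF(v,\chi_j)}}{2\pi cd_j}=f_j(z)+o(1). \]
The continuous map $(f_1^c,\dots,f_{q-1}^c,\Theta_1^c,\dots,\Theta_q^c)$ thus converges uniformly to a product map. The degree of the limit is positive, by Lemma \ref{degree}. So the map has a zero for every small $c$, and we fix one.

\step3{Conclusion.}
At this zero, $\xi$ is a critical point of $S_c$. It lies within $K\delta$ of a sum of translated elements of the sets $\cM_{d_j}$. Lemma \ref{gauge} applies if $\delta$ was chosen small, and gives $\Gamma=0$. As in \eqref{MC}, $\fF(v,\chi_j)=\mathbf M_jC_j$ with $\mathbf M_j$ invertible. Therefore $C_j=0$ for $j<q$.

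Now apply \eqref{force} with a cutoff $\chi$ equal to $1$ on a very large disc. Its left-hand side is $\mathbf M_qC_q$. Since $v$ has finite energy and $J(v)\in L^1+L^2$, the right-hand side tends to zero when $\chi$ is dilated. Hence $C_q=0$, and $(\TW_c)(v)=0$ by \eqref{EL}.

As $c\to0$, the zeros approach those of the product map. So $z$ tends to the given configuration, and $\xi_{d_j}(y_j)$ approaches $\cM_{d_j}$. With elliptic regularity, this gives the convergence of $v(x_j+\cdot)$ to profiles of degree $d_j$, radial if $|d_j|\le3$. It also gives $\int\eta^2\to2\pi\sum d_j^2$, by \eqref{bmr}, and the momentum follows from \eqref{poho}. No further profile can be extracted, so $|v|\to1$ far from the $x_j$. The energy is given by Theorem \ref{limit}. \qed

\end{document}
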